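# Bochner measures of non-unitary representations and the uniformly bounded dual of GL(n)

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G=KAK$ be a real reductive group and let $\pi$ be a representation of $G$ on a Hilbert space. If $\pi$ is unitary, the restriction to $A$ of each matrix coefficient is the Fourier transform of a finite measure. Krötz, Kunze and Stanton [KKS] call this the Bochner measure of the coefficient. In real rank one they show that it still exists, for smooth vectors, on a strip of non-unitary principal series. They also ask what must be added to positive definiteness on $A$ to obtain positive definiteness on $G$.

All coefficients of $\pi$ have Bochner measures exactly when $\pi$ is *uniformly bounded*, that is, $\sup_g\|\pi(g)\|<\infty$ (Lemma 1.1). To find how far this method extends beyond the unitary dual, one must therefore determine the irreducible uniformly bounded representations.

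This problem goes back to Ehrenpreis and Mautner [EM] and to Kunze and Stein [KS1], who treated $SL(2,\mathbb R)$. Kunze and Stein then continued the principal series of $SL(n,\mathbb C)$ to a tube of uniformly bounded representations [KS2]. Stein [St] did the same for a degenerate series of $SL(2m,\mathbb C)$, and in this way found his complementary series. Cowling [C] reached the full open strip in real rank one. See [ACD] for more history. To our knowledge no classification has been available for any simple group of higher rank. We give one for $G_n=GL(n,F)$, where $F=\mathbb R$ or $\mathbb C$.

Let $\nu=|\det|_F$, with $|z|_{\mathbb C}=z\bar z$, and let $\times$ denote normalized parabolic induction. The letter $\delta$ denotes either a unitary character of $G_1$ or, if $F=\mathbb R$, a unitary discrete series representation of $G_2$. We put $\deg\delta=1$ or $2$ accordingly. Let $u(\delta,m)$ be the Langlands quotient of $\delta\nu^{(m-1)/2}\times\cdots\times\delta\nu^{(1-m)/2}$. It is a unitary character of $G_m$ or a Speh representation of $G_{2m}$. Let $P_n\subset G_n$ consist of the matrices with last row $(0,\dots,0,1)$.

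**Theorem.** *An irreducible Harish-Chandra module of $G_n$ has a uniformly bounded realization on a Hilbert space if and only if it is of the form*
$$u(\delta_1,m_1)\nu^{s_1}\times\cdots\times u(\delta_l,m_l)\nu^{s_l},\qquad -\tfrac12<s_i<\tfrac12,\tag{0.1}$$
*with*
$$\sum_{i:\ m_i=m}s_i\deg\delta_i=0\qquad\text{for every } m\ge1 .\tag{0.2}$$
*The factors are unique up to order. The realization is unique up to similarity, and it remains irreducible on $P_n$.*

The unitary dual, found by Vogan [V2] and Tadić [T], consists of the products (0.1) whose list of factors is invariant under $s_i\mapsto-s_i$. Uniform boundedness replaces this symmetry by one linear equation for each $m$. For example, on $GL(3,\mathbb R)$ the representation $\sigma\nu^s\times\nu^{-2s}$ is uniformly bounded for $|s|<\frac14$ if $\sigma$ is in the discrete series. If $\sigma$ is a unitary character of $G_2$, it is not uniformly bounded for any $0<|s|<\frac14$.

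In §1 we collect the known results that we use. In §§2–3 we prove necessity by showing that $\pi\times\pi^h$ is *unitary* whenever $\pi$ is irreducible and uniformly bounded, $\pi^h$ being the Hermitian dual. This adapts Bernstein's use of $P_n$-invariant forms [Be], Sahi's adduced representations [S], and Tadić's use of unique factorization [T]. In §4 we follow [KS2] and [St] in normalizing representations so that they agree on a large subgroup. We show that the remaining dependence on the parameters is conjugation by a gamma factor. In §5 we continue this formula analytically and prove sufficiency. In §6 we apply the theorem to the Kunze–Stein tube, to spherical functions, and to the question of [KKS].

## §1. Preliminaries

Hilbert spaces are separable, representations are strongly continuous, and intertwiners are bounded. We abbreviate "uniformly bounded" to u.b. An *irreducible* representation of $G_n$ is understood to be admissible. We write $\simeq$ for similarity, that is, the existence of an invertible intertwiner. We write $\cong$ for infinitesimal equivalence, and we put $\pi^h(g)=\pi(g^{-1})^*$.

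**Lemma 1.1.** *For a Hilbert space representation $\pi$ of $G=KAK$ the following are equivalent:*

(i) *$\pi$ is u.b.;*

(ii) *$A$ acts unitarily for an equivalent inner product;*

(iii) *on $A$, every matrix coefficient is the Fourier transform of a finite complex measure.*

*Proof.* Averaging the inner product with an invariant mean on $A$ gives (i)⇒(ii). The spectral theorem gives (ii)⇒(iii). Under (iii), $\pi(A)$ is bounded by the Banach–Steinhaus theorem. Since $\pi(K)$ is bounded, (i) follows. ∎

We write $|g|=\nu(g)$, and we regard characters of $F^\times$ as characters of $G_n$ through the determinant. Let $\psi$ be the standard additive character of $F$.

Let $\mathcal L$ be the set of products (0.1). Call such a product *balanced* if (0.2) holds. For $\pi\in\mathcal L$, let $\pi^-\in\mathcal L$ be obtained by lowering each $m_i$ by one and dropping the factors with $m_i=1$. Let $\pi^{(j)}$ be the result of doing this $j$ times.

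We use five groups of known results.

**(R1)** [V2], [T]; see also [BR]. The Grothendieck groups of the $G_n$ form a polynomial ring over $\mathbb Z$ under $\times$, in which the $u(\delta,m)\nu^s$, $s\in\mathbb R$, are distinct primes. The unitary dual is as described in the introduction. It follows that every $\pi\in\mathcal L$ is irreducible, since $\pi\times\pi^h$ is.

**(R2)** Let $F=\mathbb R$. For $\kappa\ge1$ let $\delta_\kappa$ be the discrete series with infinitesimal character $\{\pm\kappa/2\}$. Then $u(\delta_\kappa,m)$ is a constituent of the product $\nu^{\kappa/2}\times\operatorname{sgn}^{\kappa+1}\nu^{-\kappa/2}$ of two characters of $G_m$. It has a unitary realization on a weighted $L^2$ space of scalar functions of an $m\times m$ matrix $\xi$, in which $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by $\psi(\operatorname{tr}\xi b)$ [SS]. Moreover, $u(\delta_{\kappa+1},m)\times u(\delta_{\kappa-1},m)$ is a constituent of $u(\delta_\kappa,m)\nu^{1/2}\times u(\delta_\kappa,m)\nu^{-1/2}$ [BR]. Here $u(\delta_0,m)$ means $1\times\operatorname{sgn}$.

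**(R3)** [AGS, Theorem A, §§3–4]. Let $U_d\subset P_n$ be the unipotent radical of type $(n-d,1,\dots,1)$, and put $\theta_d(u)=\psi(\sum_{j>n-d}u_{j,j+1})$.

* The $(\mathfrak u_d,\theta_d)$-coinvariants of a Harish-Chandra module form a Harish-Chandra module of $G_{n-d}$.
* The derivative $D^d$ is an exact functor from smooth admissible representations of depth $\le d$ to smooth admissible representations of $G_{n-d}$. The representation $D^d\pi$ maps onto the $(\mathfrak u_d,\theta_d)$-coinvariants of $\pi$, twisted by $\nu^{-(d-1)/2}$.
* A product of $d$ characters of $G_{n_1},\dots,G_{n_d}$ has depth $d$, and its subquotients have depth $\le d$. The functor $D^d$ takes it to the product of the same characters of $G_{n_1-1},\dots,G_{n_d-1}$.
* If $\pi$ is irreducible and unitary, and $\pi^-$ lives on $G_{n-d}$, then $\pi|_{P_n}\simeq\operatorname{Ind}_{G_{n-d}U_d}^{P_n}(\pi^-\otimes\theta_d)$.

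**(R4)** The Godement–Jacquet factor $\gamma(z,\pi)$ equals the gamma factor of the Langlands parameter of $\pi$. Every constituent of $\pi_1\times\pi_2$ has gamma factor $\gamma(z,\pi_1)\gamma(z,\pi_2)$ [GJ], [J1]. Block equivalence is generated by occurrence in a common standard module [V1, Theorem 9.2.11]. Hence two irreducible Harish-Chandra modules with a non-split extension have the same infinitesimal character and the same gamma factor.

**(R5)** [Ba]. An eigendistribution of the center of $U(\mathfrak g)$ on $G_n$ which is invariant under conjugation by $P_n$ is invariant under conjugation by $G_n$.

**Lemma 1.2.** *If $\pi\cong\pi'$ are irreducible Hilbert space representations of $G_n$, then every $P_n$-intertwiner $T:\pi\to\pi'$ is a $G_n$-intertwiner.*

*Proof.* By the Casselman–Wallach theorem we may identify the smooth vectors of $\pi$ and $\pi'$, and also their distribution vectors. For $f\in C_c^\infty(G_n)$, the operator $\pi(f)$ is then of trace class from $\mathcal H_{\pi'}$ to $\mathcal H_\pi$. Apply (R5) to $f\mapsto\operatorname{tr}(T\pi(f))$. It gives
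$$\operatorname{tr}\big((\pi'(g)T\pi(g)^{-1}-T)\pi(f)\big)=0\qquad (g\in G_n).$$
The operators $\pi(f)$ include all $K$-finite operators of finite rank, so the assertion follows. ∎

**Lemma 1.3.** *Let $\pi_1,\pi_2\in\mathcal L$ have the same infinitesimal character and the same gamma factor. If $\pi_1^-\cong\pi_2^-$, then $\pi_1\cong\pi_2$.*

*Proof.* The factors with $m_i\ge2$ agree. Cancelling them, we may assume that all $m_i=1$.

A factor contributes to the infinitesimal character a pair $x,y$ with $x-y\in\mathbb Z$ and $|\operatorname{Re}(x+y)|<1$. For $F=\mathbb C$, one entry is holomorphic and the other antiholomorphic. For $F=\mathbb R$, the case $x=y$ stands for a character, which contributes a single entry.

Choose an entry $x$ with $|\operatorname{Re}x|$ maximal. At most one $y\in x+\mathbb Z$ satisfies both $|\operatorname{Re}(x+y)|<1$ and $|\operatorname{Re}y|\le|\operatorname{Re}x|$. So the partner of $x$ is determined. By induction, the infinitesimal character determines the factors, except that for $F=\mathbb R$ it does not distinguish $\nu^x$ from $\operatorname{sgn}\nu^x$.

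The quotient of the gamma factors of these two characters is a constant times $\cot\frac\pi2(z+x)$. Distinct numbers $x$ with $|\operatorname{Re}x|<\frac12$ are incongruent modulo $\mathbb Z$, so these functions are multiplicatively independent. Thus the gamma factor determines the signs. ∎

## §2. Restriction to $P_n$

A u.b. representation of a closed subgroup is induced just as a unitary one is, with the $L^2$ norm taken along a Borel section. The result is u.b., and different sections give similar representations. Induction in stages holds, and induction commutes with $\pi\mapsto\pi^h$. In particular, products of u.b. representations are u.b.

Write $P_n=G_{n-1}\ltimes V$ with $V=F^{n-1}$. The character $\theta(v)=\psi(v_{n-1})$ has stabilizer $P_{n-1}$ in $G_{n-1}$. For a representation $\sigma$ of $G_{n-1}$, let $E\sigma$ be its extension to $P_n$ trivial on $V$. For a representation $\tau$ of $P_{n-1}$, let $I\tau=\operatorname{Ind}_{P_{n-1}V}^{P_n}(\tau\otimes\theta)$. Then
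$$I^{d-1}E\sigma\simeq\operatorname{Ind}_{G_{n-d}U_d}^{P_n}(\sigma\otimes\theta_d),\qquad (I^{d-1}E\sigma)|_{G_{n-1}}\simeq\sigma\times\mathcal W_{d-1},\tag{2.1}$$
where $\mathcal W_j$ is the unitary representation of $G_j$ induced from a nondegenerate character of a maximal unipotent subgroup.

Mackey's analysis of $P_n$ carries over to u.b. representations.

**Proposition 2.1.** *Every u.b. representation $\pi$ of $P_n$ is similar to $\bigoplus_{d=1}^nI^{d-1}E(\pi_{[d]})$, with $\pi_{[d]}$ a u.b. representation of $G_{n-d}$. One has*
$$\operatorname{Hom}_{P_n}(\pi,\pi')=\bigoplus_d\operatorname{Hom}_{G_{n-d}}(\pi_{[d]},\pi'_{[d]}),$$
*and the functors $\pi\mapsto\pi_{[d]}$ are exact.*

*Proof.* By induction on $n$, it suffices to write $\pi\simeq E\sigma\oplus I\tau$ and to describe the intertwiners.

By averaging we may assume that $V$ acts unitarily. Let $\mathbf E$ be its spectral measure. Uniqueness of Fourier transforms gives $\pi(g)\mathbf E(\Delta)\pi(g)^{-1}=\mathbf E(g\Delta)$ for $g\in G_{n-1}$. The range of $\mathbf E(\{0\})$ is the summand $E\sigma$.

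On the complementary summand, $\mathbf E$ lives on the orbit $P_{n-1}\backslash G_{n-1}$. Similar spectral measures are unitarily equivalent, so $\mathbf E$ has invariant measure class and constant multiplicity. The space is therefore $L^2(P_{n-1}\backslash G_{n-1};\mathcal K)$ for some Hilbert space $\mathcal K$. The operator $\pi(g)$ is the quasi-regular operator followed by multiplication by an operator function $c(x,g)$. This function may be taken jointly measurable. It is bounded with bounded inverse and satisfies the cocycle identity almost everywhere.

Regard $x$ as an element of $G_{n-1}$. By Fubini's theorem there is an $x_0$ such that $b(y)=c(x_0,x_0^{-1}y)$ satisfies $c(x,g)=b(x)^{-1}b(xg)$ almost everywhere. For $p\in P_{n-1}$, the identity $c(px,g)=c(x,g)$ shows that $b(px)b(x)^{-1}$ equals a constant $\tau(p)$ almost everywhere. Then $\tau$ is a bounded measurable representation, hence continuous, and $f\mapsto bf$ is a similarity onto $I\tau$.

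An intertwiner respects the spectral measures, so it is decomposable. Since it commutes with $G_{n-1}$, it is given in the induced picture by a constant intertwiner of the fibres. This proves the formula for $\operatorname{Hom}$ and also exactness. ∎

The next lemma is due to Sahi [S] in the unitary case.

**Lemma 2.2.** *Let $\pi_1,\pi_2$ be u.b. with $\pi_i|_{P_{n_i}}\simeq I^{d_i-1}E\sigma_i$. Then*
$$(\pi_1\times\pi_2)|_{P_{n_1+n_2}}\simeq I^{d_1+d_2-1}E(\sigma_1\times\sigma_2).$$

*Proof.* The product $\pi_1\times\pi_2$ is induced from the stabilizer of a subspace $W\subset F^n$, with $\pi_1$ placed on $GL(W)$ and $\pi_2$ on $GL(F^n/W)$. For representations $\tau$ of $P_a$ and $\pi$ of $G_b$, with $a+b=n$, define two representations of $P_n$ in the same way. For $\tau\times\pi$, use an $a$-dimensional subspace containing the last basis vector. For $\pi\times\tau$, use a $b$-dimensional subspace of $F^{n-1}$. We claim that
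$$(\pi_1\times\pi_2)|_P\simeq\pi_1|_P\times\pi_2,$$
$$I\tau\times\pi\simeq I(\tau\times\pi),\qquad E\sigma\times\pi\simeq I(\sigma\times\pi|_P),$$
$$\sigma\times I\tau\simeq I(\sigma\times\tau),\qquad \sigma\times E\sigma'\simeq E(\sigma\times\sigma').$$
Applied in this order, these formulas give the lemma.

The first line holds because the subspaces not contained in $F^{n-1}$ form a $P_n$-orbit of full measure. The last line is induction in stages.

For the middle line, let a closed subgroup $H\subset G_{n-1}$ preserve a subspace $V_0\subset V$ and a character $\theta_0$ of $V_0$. Suppose that $H$ has an orbit of full measure among the extensions of $\theta_0$ to $V$. Let $\theta'$ be a point of this orbit, with stabilizer $H'$. Then for every u.b. representation $\alpha$ of $H$,
$$\operatorname{Ind}_{HV_0}^{HV}(\alpha\otimes\theta_0)\simeq\operatorname{Ind}_{H'V}^{HV}(\alpha|_{H'}\otimes\theta').$$
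For trivial $\alpha$ this is the Fourier transform along $V/V_0$. The general case follows by tensoring with $\alpha$.

Apply this with $V_0=W\cap F^{n-1}$ and with $H$ the full stabilizer of $(V_0,\theta_0)$. For $I\tau\times\pi$, the character $\theta_0$ is nontrivial and $H$ is transitive on its extensions. For $E\sigma\times\pi$, it is trivial and $H$ is transitive on the nontrivial extensions. Inducing up to $P_n$ gives the middle line. ∎

**Lemma 2.3.** *Let $\pi$ be irreducible and u.b., with $\pi|_{P_n}\simeq I^{d-1}E\sigma$. Then $\sigma$ is admissible of finite length. If $\pi$ has depth $\le d$, then $\sigma$ is infinitesimally a quotient of $D^d\pi$.*

*Proof.* In the model (2.1), Sobolev's lemma shows that smooth vectors of $\pi$ are smooth functions on $P_n$. It also shows that evaluation at the identity is a continuous map $\pi^\infty\to\mathcal H_\sigma$.

The space $\pi^\infty$ is $P_n$-stable and dense, so this map has dense image, already on the $K$-finite vectors. It factors through the $(\mathfrak u_d,\theta_d)$-coinvariants, and it intertwines the action of $G_{n-d}$ with $\sigma\nu^{(d-1)/2}$. Now apply (R3). ∎

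## §3. The conditions are necessary

**Lemma 3.1.** *Let $\sigma_1,\sigma_2$ be u.b. realizations of members of $\mathcal L$. If there is a nonzero intertwiner $T:\sigma_1\times\mathcal W_{j_1}\to\sigma_2\times\mathcal W_{j_2}$, then $\sigma_1\cong\sigma_2$.*

*Proof.* Let $C$ be the finite set of entries of the infinitesimal characters of $\sigma_1$ and $\sigma_2$. Disintegrate $\mathcal W_j=\int^\oplus\mathcal W_{j,\xi}\,d\xi$ according to the infinitesimal character $\xi$. Each $\mathcal W_{j,\xi}$ is a Hilbert sum of irreducible representations. Since $\mathcal W_j\nu^{it}\simeq\mathcal W_j$, the class of the measure $d\xi$ is invariant under adding $it$ to all entries. By Fubini's theorem, almost every $\xi$ has no entry in $C$.

The center of $U(\mathfrak g)$ acts on $\sigma_i\times\mathcal W_{j_i}=\int^\oplus\sigma_i\times\mathcal W_{j_i,\xi}\,d\xi$ by multiplication operators, and these separate the fibres. Their closures are normal and are intertwined by $T$. By the Fuglede–Putnam theorem, $T$ intertwines their spectral measures and is therefore decomposable.

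We obtain a nonzero intertwiner $\sigma_1\times\tau_1\to\sigma_2\times\tau_2$, where the $\tau_i$ are irreducible and unitary, with infinitesimal characters avoiding $C$. Both products lie in $\mathcal L$. So they are irreducible and have the same prime factors. The factors of $\sigma_i$ are exactly those whose infinitesimal character meets $C$. ∎

**Theorem 3.2.** *Let $\pi,\pi'$ be irreducible u.b. representations of $G_n$.*

(a) *$\pi\times\pi^h$ is similar to an irreducible unitary representation.*

(b) *$\pi$ is a balanced member of $\mathcal L$. If $n\ge1$, then $\pi|_{P_n}\simeq I^{d-1}E\sigma$ with $\sigma\cong\pi^-$.*

(c) *If $\pi\cong\pi'$, then $\pi\simeq\pi'$.*

(d) *If $\pi\not\cong\pi'$, then every exact sequence $0\to\pi\to\mathcal E\to\pi'\to0$ of u.b. representations splits.*

*Proof.* We prove the four statements together by induction on $n$. They are trivial for $n=0$.

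*The restriction to $P_n$.* By Lemma 1.2, $\pi|_{P_n}$ has scalar commutant. Proposition 2.1 then gives $\pi|_{P_n}\simeq I^{d-1}E\sigma$ for a single $d$, and $\sigma$ has scalar commutant. By Lemma 2.3, $\sigma$ has a finite composition series of closed subspaces.

Let $\sigma_0$ be the top quotient of this series, and consider the lowest composition factor infinitesimally equivalent to $\sigma_0$. By (d) for $G_{n-d}$, that factor can be moved past each factor below it. By (c) for $G_{n-d}$, it follows that $\sigma$ has a subrepresentation similar to $\sigma_0$. The composite $\sigma\to\sigma_0\to\sigma$ is a nonzero scalar. Hence $\sigma$ is irreducible.

(a) Put $\Pi=\pi\times\pi^h$. By Lemma 2.2,
$$\Pi|_{P_{2n}}\simeq I^{2d-1}E(\sigma\times\sigma^h).\tag{3.1}$$
By (a) for $\sigma$, the right side is similar to an irreducible unitary representation of $P_{2n}$. So $\Pi$ is irreducible, and it has an equivalent inner product $\langle T\cdot,\cdot\rangle$ invariant under $P_{2n}$. Thus $T$ is a $P_{2n}$-intertwiner from $\Pi$ to $\Pi^h=\pi^h\times\pi$. The Grothendieck ring is commutative, so $\Pi^h\cong\Pi$. By Lemma 1.2, the inner product is $G_{2n}$-invariant.

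(b) By (a) and (R1), $\pi\times\pi^h$ is a product of primes $u(\delta,m)\nu^s$ with $|s|<\frac12$. Unique factorization gives $\pi\in\mathcal L$.

Comparing (3.1) with the last statement of (R3), we obtain $\sigma\times\sigma^h\cong\pi^-\times(\pi^-)^h$. Thus $\sigma$ and $\pi^-$ involve the same pairs $(\delta_i,m_i)$, and $d=\sum\deg\delta_i$, the sum being over the factors of $\pi$. It remains to compare the exponents of $\sigma$ and $\pi^-$.

By (R2), $\pi$ is a constituent of a product $J$ of $d$ characters. Also $\pi^{(j)}$ is a constituent of the product $J^{(j)}$ obtained by lowering all block sizes by $j$ and dropping the blocks that disappear. By Lemma 2.3 and (R3), $\sigma$ is a constituent of $J^{(1)}$.

By (b) for smaller groups, $\sigma^{(j)}$ has a u.b. realization whose restriction to $P$ is $I^{d'-1}E\sigma^{(j+1)}$. Here $d'$ is the number of characters in $J^{(j+1)}$. So the same argument can be repeated, and it shows that $\sigma^{(j)}$ is a constituent of $J^{(j+1)}$ for every $j$. By (R4), $\sigma^{(j)}$ and $\pi^{(j+1)}$ have the same infinitesimal character and gamma factor. Lemma 1.3 and descending induction on $j$ give $\sigma\cong\pi^-$.

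Since $\sigma$ is balanced, (0.2) holds for $\pi$ when $m\ge2$. The central character of $\pi$ is bounded, so $\sum_i m_is_i\deg\delta_i=0$. This gives (0.2) for $m=1$.

(c) By (b), and by (c) for $G_{n-d}$, the restrictions of $\pi$ and $\pi'$ to $P_n$ are similar. Apply Lemma 1.2.

(d) Suppose first that $\pi^-\cong\pi'^-$. By Lemma 1.3 and (R4), the sequence of Harish-Chandra modules splits. The closure of the complementary submodule is an irreducible u.b. representation with a nonzero intertwiner to $\pi'$. By (c) and Schur's lemma this intertwiner is invertible, so the sequence splits.

Now suppose that $\pi^-\not\cong\pi'^-$. Then $n\ge2$. By (b), Proposition 2.1, and (d) for smaller groups, there is a $P_n$-equivariant section $T_1:\pi'\to\mathcal E$. Composition with $g\mapsto{}^tg^{-1}$ replaces irreducible modules by their contragredients, and this commutes with $\pi\mapsto\pi^-$. So there is also a ${}^tP_n$-equivariant section $T_2$.

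The difference $T_1-T_2$ is a $G_{n-1}$-intertwiner $\pi'\to\pi$. It vanishes by (2.1) and Lemma 3.1. Since $P_n$ and ${}^tP_n$ generate $G_n$, the section $T_1$ is $G_n$-equivariant. ∎

This proves the Theorem except for the existence of the realizations.

## §4. The normalized realization

Fix $m\ge1$ throughout §§4–5, and let $\mathbf 1$ be the trivial representation of $G_m$. For $k\ge1$ put $r=(k-1)m$. Let $M_{r,m}$ be the space of $r\times m$ matrices. In $G_{km}$ consider
$$Q_k=\left\{\begin{pmatrix}a&b\\0&1_m\end{pmatrix}:a\in G_r,\ b\in M_{r,m}\right\},\qquad n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bar n(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix}.$$

Let $\mathcal S_1$ be the one-dimensional representation of the trivial group $Q_1$. For $k\ge2$ put $e=(0,1_m)\in M_{m,r}$. Its stabilizer in $G_r$ is $Q_{k-1}$. Let $\mathcal S_k$ be induced from the representation $\mathcal S_{k-1}\otimes\psi(\operatorname{tr}eb)$ of $Q_{k-1}\ltimes M_{r,m}$.

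Explicitly, choose a Borel map $\xi\mapsto g_\xi\in G_r$ with $eg_\xi=\xi$, defined for $\xi\in M_{m,r}$ of rank $m$. Then $\mathcal S_k$ acts on $\mathcal H_k=L^2(M_{m,r};\mathcal H_{k-1})$ by
$$\mathcal S_k(n(b))\varphi(\xi)=\psi(\operatorname{tr}\xi b)\varphi(\xi),\qquad \mathcal S_k(a)\varphi(\xi)=|a|^{m/2}\mathcal S_{k-1}(g_\xi ag_{\xi a}^{-1})\varphi(\xi a).\tag{4.1}$$
By Mackey's theory, $\mathcal S_k$ is an irreducible unitary representation. Its restriction to $G_r$ is induced from a character of a unipotent subgroup, so it is tempered.

Let $\mathcal C_k$ be the set of classes of unitary representations of $G_{km}$ whose restriction to $Q_k$ is equivalent to $\mathcal S_k$. Put $\mathcal C=\bigcup_k\mathcal C_k$. Each $X\in\mathcal C_k$ is irreducible. By Schur's lemma it has *exactly one* realization on $\mathcal H_k$ extending $\mathcal S_k$. We call this the normalized realization, and $X(g)$ always refers to it. For $m=1$ it is the Kirillov model. Related models of $p$-adic Speh representations occur in [LM].

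A bounded Borel function $\mu$ on the tempered dual of $G_r$ acts on $\mathcal H_k$ through the central decomposition of $\mathcal S_k|_{G_r}$. For $X,Y\in\mathcal C_k$ and $|\mu|=1$, we write
$$Y=\mu\cdot X\qquad\text{if}\qquad Y(\bar n(c))=\mu\,X(\bar n(c))\,\mu^{-1}\ \text{ for all }c.$$

Identify tempered representations $\tau$ with their Langlands parameters. For a semisimple representation $\eta$ of the Weil group, with dual $\tilde\eta$, put
$$\gamma_\eta(\tau)=\gamma(\tfrac12,\tau\otimes\tilde\eta),\qquad\mu_\eta=\gamma_\eta/\gamma_1^{\dim\eta}.$$
These functions have modulus one when $\eta$ is bounded.

**Proposition 4.1.** *Let $X\in\mathcal C_{k-1}$, and let $\chi$ be a unitary character of $G_m$. Then $\chi\times X\in\mathcal C_k$, and*
$$(\chi\times X)(\bar n(c))=\gamma_\chi\,T_X(c)\,\gamma_\chi^{-1},\qquad T_X(c)\varphi(\xi)=X(g_\xi g_{\xi-c}^{-1})\varphi(\xi-c).\tag{4.2}$$
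*In particular, $\chi\times X=\mu_\chi\cdot(\mathbf 1\times X)$.*

*Proof.* Induce from the lower block triangular subgroup of type $(r,m)$, and restrict functions to the elements $n(x)$. This realizes $R=\chi\times X$ on $L^2(M_{r,m};\mathcal H_{k-1})$, with
$$R(n(b))f(x)=f(x+b),\qquad R(a)f(x)=|a|^{-m/2}X(a)f(a^{-1}x),$$
$$R(\bar n(c))f(x)=|p|^{-(r+m)/2}\chi(p)^{-1}X(p)f(p^{-1}x),\qquad p=1+xc.\tag{4.3}$$
Let $\hat f(\xi)=\int f(x)\psi(-\operatorname{tr}\xi x)\,dx$. The unitary map $f\mapsto X(g_\xi)\hat f(\xi)$ carries $R|_{Q_k}$ to (4.1). It carries multiplication by $\psi(\operatorname{tr}xc)$, which we denote by $M_c$, to $T_X(c)$. It remains to prove that
$$R(\bar n(c))\gamma_\chi=\gamma_\chi M_c.\tag{4.4}$$
We do this with Godement sections, as in [J2].

Since $R|_{G_r}$ is tempered, its coefficients at smooth vectors are bounded by Sobolev norms times the Harish-Chandra function $\Xi$ of $G_r$ [CHH]. Also, $\int_{G_r}|\Phi(y)|\,|y|^{r/2}\Xi(y)\,d^\times y$ is finite for every rapidly decreasing $\Phi$ on $M_{r,r}$. We may therefore integrate the Godement–Jacquet functional equation over the spectrum of $R|_{G_r}$. For Schwartz $\Phi$ and $G_r$-smooth vectors $f,f'$ this gives
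$$\int\Phi(y)|y|^{r/2}\chi(y)^{-1}\langle\gamma_\chi R(y)f,f'\rangle\,d^\times y=\int\hat\Phi(y)|y|^{r/2}\chi(y)\langle R(y^{-1})f,f'\rangle\,d^\times y,\tag{4.5}$$
where $\hat\Phi(y)=\int\Phi(y')\psi(\operatorname{tr}y'y)\,dy'$.

Let $v,v'$ be smooth vectors of $X$. Apply the tempered bound to their products with a Gaussian on $M_{r,m}$. We obtain, for some $C$ and $N$,
$$|y|^{m/2}|\langle X(y^{-1})v,v'\rangle|\le C(1+\|y\|)^N\,\Xi(y).\tag{4.6}$$
For $\Psi\in C_c^\infty(G_r\times M_{r,m})$, let $\hat\Psi$ be its Fourier transform in the first variable, and put
$$Z_\Psi(x)=\int\Psi(y,y^{-1}x)\,|y|^{(r-m)/2}\chi(y)^{-1}X(y)v\,d^\times y,$$
$$F_\Psi(x)=\int\hat\Psi(y,yx)\,|y|^{(r+m)/2}\chi(y)X(y^{-1})v\,d^\times y.$$
As $\Psi$ and $v$ vary, the vectors $Z_\Psi$ span a dense subspace. By (4.6), the second integral converges absolutely against each smooth $v'$, uniformly in $x$. So $F_\Psi(x)$ is a distribution vector of $X$.

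In (4.5) take $f=\phi\otimes v$ and $f'=\phi'\otimes v'$, with $\phi,\phi'$ Schwartz. Both sides are continuous in $\Phi\otimes\phi$ for the Schwartz topology, so we may replace $\Phi\otimes\phi$ by $\Psi$. It follows that $\gamma_\chi Z_\Psi=F_\Psi$ almost everywhere.

Now apply (4.3) to $F_\Psi$ and substitute $y\mapsto yp$. The effect is to replace $\hat\Psi(y,yx)$ by $\hat\Psi(y+yxc,yx)$. Hence $R(\bar n(c))F_\Psi=F_{\Psi^c}$, where $\Psi^c(y,z)=\psi(\operatorname{tr}yzc)\Psi(y,z)$. Since $Z_{\Psi^c}=M_cZ_\Psi$, this proves (4.4). ∎

**Lemma 4.2.** *The class $\mathcal C$ is closed under products and contains every $u(\delta,m)$.*

*Proof.* Let $Y\in\mathcal C_k$ and $X\in\mathcal C_j$. The group $Q_{k+j}$ is the stabilizer of a surjection $\ell:F^{(k+j)m}\to F^m$. It is transitive on the $km$-dimensional subspaces $W$ with $\ell(W)=F^m$, and these have full measure. The stabilizer of such a $W$ acts on $W$ through a copy of $Q_k$.

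So $(Y\times X)|_{Q_{k+j}}$ depends on $Y$ only through $Y|_{Q_k}$. By Proposition 4.1, the $k$-fold product $\mathbf 1^k$ lies in $\mathcal C_k$ and $\mathbf 1^k\times X$ lies in $\mathcal C$. Hence $Y\times X\in\mathcal C$.

The last assertion is clear for characters. For Speh representations it follows from the realization in (R2) and the imprimitivity theorem. ∎

Products in $\mathcal C$ are irreducible, so their normalized realizations do not depend on the order of the factors. We may therefore apply Proposition 4.1 to any factor which is a character.

Given $\delta_1,\dots,\delta_l$, put
$$\mathcal T=\Big\{s\in\mathbb C^l:\ |\operatorname{Re}s_i|<\tfrac12,\ \sum_i s_i\deg\delta_i=0\Big\},\qquad\eta_s=\bigoplus_i\delta_i\nu^{s_i}.$$
Let $\mathcal T_0$ be the set of purely imaginary points of $\mathcal T$. Write $u(\eta_s)$ for the product of the $u(\delta_i,m)\nu^{s_i}$. The next lemma is where both conditions of the Theorem enter.

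**Lemma 4.3.** *The functions $\mu_{\eta_s}(\tau)^{\pm1}$ are holomorphic in $s\in\mathcal T$. They are bounded uniformly in the tempered representation $\tau$ of $G_r$, and locally uniformly in $s$.*

*Proof.* Let $\phi$ be an irreducible bounded representation of the Weil group, and let $\|\phi\|$ be the norm of its infinitesimal character. Its $L$-factor is $\Gamma_{\mathbb R}(z+w)$ or $\Gamma_{\mathbb C}(z+w)$ with $\operatorname{Re}w\ge0$. The $L$-factor of $\tilde\phi$ has $\bar w$ in place of $w$. Thus $\gamma(\frac12-z,\phi)$ has no zeros or poles for $|\operatorname{Re}z|<\frac12$. Stirling's formula gives
$$|\gamma(\tfrac12-z,\phi)|\asymp(1+\|\phi\|)^{[F:\mathbb R]\,\dim\phi\,\operatorname{Re}z},$$
uniformly in $\phi$ and locally uniformly in this strip.

Let $\phi_0$ be an irreducible summand of $\tau$. Every summand $\phi$ of $\phi_0\otimes\tilde\delta_i$ satisfies $1+\|\phi\|\asymp1+\|\phi_0\|$. Therefore
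$$|\gamma(\tfrac12,\phi_0\otimes\tilde\eta_s)|\asymp(1+\|\phi_0\|)^{[F:\mathbb R]\,\dim\phi_0\,\sum_i\deg\delta_i\operatorname{Re}s_i}=1.$$
Multiply over the at most $r$ summands $\phi_0$. ∎

## §5. Analytic continuation

Say that a family $X_s\in\mathcal C_k$, $s\in\mathcal T_0$, *extends* if each function $s\mapsto X_s(g)$ has a holomorphic operator-valued extension to $\mathcal T$ which is bounded uniformly in $g$ and locally uniformly in $s$.

The set $\mathcal T_0$ is a set of uniqueness for holomorphic functions on $\mathcal T$. So Vitali's theorem applies: a locally bounded sequence of holomorphic functions which converges on $\mathcal T_0$ converges on $\mathcal T$.

**Lemma 5.1.** *If $X_s$ extends, then $X_s$ is a u.b. representation for every $s\in\mathcal T$. Suppose in addition that $X_s\cong Y\times u(\eta_s)$ on $\mathcal T_0$, where $Y$ is a fixed irreducible unitary representation, possibly of $G_0$. Then the same equivalence holds on $\mathcal T$.*

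*Proof.* The group law persists by analytic continuation. Weak continuity, and hence strong continuity, follows from Vitali's theorem.

Let $\varepsilon$ be the idempotent attached to a finite set of $K$-types. The operators $X_s(\varepsilon)$ form a holomorphic family of idempotents, so they have constant finite rank. The function $\operatorname{tr}X_s(g)X_s(\varepsilon)$ is holomorphic in $s$. It agrees with the corresponding trace for $Y\times u(\eta_s)$ on $\mathcal T_0$, hence on $\mathcal T$. Since $Y\times u(\eta_s)\in\mathcal L$ is irreducible, these traces identify the Harish-Chandra module of $X_s$. ∎

**Lemma 5.2.** *If $X_s=\mu_{\eta_s}\cdot X$ on $\mathcal T_0$ for a fixed $X\in\mathcal C_k$, $k\ge2$, then $X_s$ extends.*

*Proof.* Let $\bar N=\{\bar n(c)\}$. A coset $Q_kg$ is determined by the last $m$ rows of $g$. For $g=\bar n(c)\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$ these rows are $(ca,\,cb+1)$. So $Q_k\bar NQ_k$ contains a dense open set, and therefore $G_{km}=Q_k\bar NQ_k\bar NQ_k$.

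On $Q_k$ the family is constant and unitary. On $\bar N$ it extends by Lemma 4.3. Hence it extends on $G_{km}$, with
$$\|X_s(g)\|\le\|\mu_{\eta_s}\|_\infty^2\,\|\mu_{\eta_s}^{-1}\|_\infty^2.\qquad∎$$

**Lemma 5.3.** *Let $X_s\in\mathcal C_{k-1}$ for $s\in\mathcal T_0$. If $\mathbf 1\times X_s$ extends, then $X_s$ extends.*

*Proof.* By (4.2), the operators $T_{X_s}(c)$ extend holomorphically. They have a bound $C(s)$ which is independent of $c$ and locally bounded in $s$.

Let $q,q'\in Q_{k-1}$, $v,w\in\mathcal H_{k-1}$ and $\alpha\in L^1(M_{m,r})$. Write $\alpha(\xi)=\alpha_1(\xi-c)\overline{\alpha_2(\xi)}$ with $\|\alpha_1\|_2\|\alpha_2\|_2=\|\alpha\|_1$. For $s\in\mathcal T_0$,
$$\int\alpha(\xi)\big\langle X_s\big(qg_\xi(q'g_{\xi-c})^{-1}\big)v,w\big\rangle\,d\xi=\big\langle T_{X_s}(c)\big(\alpha_1\otimes\mathcal S_{k-1}(q')^{-1}v\big),\ \alpha_2\otimes\mathcal S_{k-1}(q)^{-1}w\big\rangle.$$
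The map $(q,q',c,\xi)\mapsto(qg_\xi,\,q'g_{\xi-c})$ is an isomorphism of measure classes onto $G_r\times G_r$. Integrating over $q,q',c$, we find that for $f\in L^1(G_r\times G_r)$ the function
$$s\mapsto\iint f(g,g')\langle X_s(gg'^{-1})v,w\rangle\,dg\,dg'$$
extends holomorphically, with bound $C(s)\|f\|_1\|v\|\|w\|$. Let $f$ run through an approximate point mass at $(g,1)$, and apply Vitali's theorem. ∎

For products of characters, and so for $F=\mathbb C$, Proposition 4.1 and Lemmas 5.1–5.2 already give the required continuation. We reach the Speh representations through the ends of complementary series.

Call a bounded parameter $\eta$ *good* if there is an $N\ge0$ such that
$$X\times\mathbf 1^N\times u(\eta\nu^{it})=\mu_{\eta\nu^{it}}\cdot\big(X\times\mathbf 1^{N+\dim\eta}\big)\qquad\text{for all }X\in\mathcal C,\ t\in\mathbb R.\tag{5.1}$$
The number $N$ may always be increased. If $\delta_1,\dots,\delta_l$ are good, we can apply (5.1) to one factor at a time. For large $N$ we get
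$$X\times\mathbf 1^N\times u(\eta_s)=\mu_{\eta_s}\cdot\big(X\times\mathbf 1^{N+\dim\eta_s}\big)\qquad(s\in\mathcal T_0).\tag{5.2}$$
By Lemma 5.2 this family extends.

**Proposition 5.4.** *Every $\delta$ is good.*

*Proof.* Characters are good by Proposition 4.1. So let $F=\mathbb R$, and let $\delta_0$ denote the parameter $1\oplus\operatorname{sgn}$, which is good. Consider the pairs
$$(\delta,\eta)=(1,\delta_1)\qquad\text{and}\qquad(\delta,\eta)=(\delta_\kappa,\ \delta_{\kappa+1}\oplus\delta_{\kappa-1}),\quad\kappa\ge1.$$
We first show that if $\delta$ is good, then so is $\eta$.

Fix $X$ and $t$, and let $N$ be as in (5.1) for $\delta$. Put $Y=X\times\mathbf 1^{N+\dim\eta}$, and say $Y\in\mathcal C_k$. Use (5.2) with two copies of $\delta\nu^{it}$, and continue to $s=(a,-a)$ with $0<a<\frac12$. By Lemma 5.1 we obtain representations
$$Y_a\cong X\times\mathbf 1^N\times u(\delta,m)\nu^{it+a}\times u(\delta,m)\nu^{it-a}$$
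on $\mathcal H_k$. They extend $\mathcal S_k$ and satisfy $Y_a(\bar n(c))=\mu_aY(\bar n(c))\mu_a^{-1}$, where $\mu_a$ denotes $\mu_{\eta_s}$ at $s=(a,-a)$. For bounded $\phi$ we have $|\gamma(\frac12+a,\phi)\gamma(\frac12-a,\phi)|=1$. Hence $|\mu_a|=1$, and $Y_a$ is unitary.

*The limit of the multipliers.* For $\epsilon=0,1$ there is the standard identity
$$\gamma(z,\tau\otimes\delta_\kappa)=\gamma(z+\tfrac\kappa2,\ \tau\otimes\operatorname{sgn}^\epsilon)\ \gamma(z-\tfrac\kappa2,\ \tau\otimes\operatorname{sgn}^{\epsilon+\kappa+1}).$$
It follows from the reflection and duplication formulas, applied to each irreducible summand of $\tau$. When $\delta=\delta_\kappa$, use it with $\epsilon=0$ at $z+\frac12$ and with $\epsilon=1$ at $z-\frac12$, and regroup the four factors. When $\delta=1$, use it with $\kappa=1$. In both cases
$$\gamma(z+\tfrac12,\tau\otimes\delta)\,\gamma(z-\tfrac12,\tau\otimes\delta)=\gamma(z,\tau\otimes\eta).$$
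Consequently $\mu_a(\tau)\to\mu_{\eta\nu^{it}}(\tau)$ as $a\to\frac12$, unless one of the two gamma factors has a pole at the limit point. The exceptional $\tau$ meet each line $\{\tau\nu^{iy}:y\in\mathbb R\}$ in a finite set. They form a null set, because $\mathcal S_k|_{G_r}$ is equivalent to all its twists by $\nu^{iy}$. Thus $\mu_a^{\pm1}\to\mu_{\eta\nu^{it}}^{\pm1}$ strongly.

*The limit of the representations.* Put $Z=X\times\mathbf 1^N\times u(\eta\nu^{it})\in\mathcal C_k$. By (R2), $Z$ is a constituent of the induced representation at $a=\frac12$. By Miličić's theorem [M], every constituent at the end of a family of irreducible unitary representations is a limit of that family in the Fell topology. So for a unit vector $v\in\mathcal H_k$ there are $a_j\to\frac12$ and unit vectors $v_j$ such that
$$\langle Y_{a_j}(g)v_j,v_j\rangle\to\langle Z(g)v,v\rangle$$
uniformly on compact sets.

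Restrict this to $Q_k$, where all the representations equal $\mathcal S_k$. The real algebraic group $Q_k$ is of type I, so $\mathcal S_k(C^*(Q_k))$ contains the projection onto $v$. Therefore $|\langle v_j,v\rangle|\to1$, and we may replace $v_j$ by $v$. Now take $g=\bar n(c)$ and use the limit of the multipliers. Since $v$ is arbitrary, $Z=\mu_{\eta\nu^{it}}\cdot Y$. Thus $\eta$ is good.

*Induction on $\kappa$.* We now know that $\delta_0$ and $\delta_1$ are good. Suppose that $\delta_{\kappa-1}$ and $\delta_\kappa$ are good. Then $\delta_{\kappa+1}\oplus\delta_{\kappa-1}$ is good. Apply (5.1) to
$$X\times u(\delta_{\kappa+1}\nu^{it})\times\mathbf 1^N\times u(\delta_{\kappa-1}\nu^{it})$$
in two ways, once for $\delta_{\kappa-1}$ and once for $\delta_{\kappa+1}\oplus\delta_{\kappa-1}$. Cancelling $\mu_{\delta_{\kappa-1}\nu^{it}}$ gives (5.1) for $\delta_{\kappa+1}$, with $N+2$ in place of $N$. ∎

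**Theorem 5.5.** *For any $m$ and any $\delta_1,\dots,\delta_l$, the normalized unitary representations $u(\eta_s)$, $s\in\mathcal T_0$, extend to a holomorphic family of u.b. realizations of $u(\eta_s)$, $s\in\mathcal T$.*

*Proof.* By Proposition 5.4 we may use (5.2) with $X=\mathbf 1$. So $\mathbf 1^{N+1}\times u(\eta_s)$ extends. Apply Lemma 5.3 $N+1$ times, and then Lemma 5.1. ∎

A balanced member of $\mathcal L$ is a product of representations $u(\eta_s)$ with $s\in\mathcal T$, one for each value of $m$ that occurs. Products of u.b. representations are u.b. Together with Theorem 3.2, this completes the proof of the Theorem.

## §6. Applications

### The Kunze–Stein tube

Take $m=1$, and let $\chi_1,\dots,\chi_n$ be unitary characters of $F^\times$.

**Corollary 6.1.** *The normalized principal series $\chi_1\nu^{s_1}\times\cdots\times\chi_n\nu^{s_n}$, $\sum s_i=0$, continues to a holomorphic family of u.b. representations on the tube*
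$$\max_i|\operatorname{Re}s_i|<\tfrac12 .$$
*In this realization $A$ acts unitarily, so every matrix coefficient has a Bochner measure. On no larger tube do all the principal series have u.b. realizations.*

*Proof.* The continuation is Theorem 5.5. The group $A$ is contained in the product of $P_n$ and the center, and both act unitarily.

If $\operatorname{Re}s$ is not in the base of the tube, choose $\operatorname{Im}s$ so that entries of the infinitesimal character coming from different factors have distinct imaginary parts. The principal series is then irreducible, and no member of $\mathcal L$ has its infinitesimal character. ∎

### Spherical functions

For $\lambda\in\mathbb C^n$ let $\varphi_\lambda$ be the spherical function of $\nu^{\lambda_1}\times\cdots\times\nu^{\lambda_n}$. The *string* of length $m$ and center $z$ is $\{z+\frac{m-1}2,\ z+\frac{m-3}2,\dots,z-\frac{m-1}2\}$.

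**Corollary 6.2.** *The function $\varphi_\lambda$ is a coefficient of a u.b. representation if and only if the entries of $\lambda$ can be partitioned into strings so that*

(i) *every center $z$ satisfies $|\operatorname{Re}z|<\frac12$;*

(ii) *for each $m$, the real parts of the centers of the strings of length $m$ sum to zero.*

*Proof.* Suppose that $\varphi_\lambda(g)=\langle\pi(g)v,w\rangle$ with $\pi$ u.b. Pass to the closed span of $\pi(G)v$, and divide by the subspace of vectors $v'$ with $\langle\pi(\cdot)v',w\rangle=0$. The quotient is u.b., and its Harish-Chandra module is the irreducible module generated by $\varphi_\lambda$. So the question is whether this module satisfies (0.1) and (0.2).

A product (0.1) is spherical exactly when all its factors are characters $\nu^z$. Such a character of $G_m$ has as its parameter the string of length $m$ and center $z$. ∎

### Positive definiteness

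Problem 1 of [KKS] asks for conditions under which a function that is positive definite on $A$ is positive definite on $G$. For the spherical functions of $GL(n)$ we obtain a necessary and sufficient condition.

**Corollary 6.3.** *An irreducible u.b. representation $\pi$ of $G_n$ with $\pi\cong\pi^h$ is similar to a unitary representation. Consequently, $\varphi_\lambda$ is positive definite on $G_n$ if and only if it is positive definite on $A$ and is a coefficient of a Hilbert space representation all of whose coefficients have Bochner measures.*

*Proof.* If $\pi\in\mathcal L$ and $\pi\cong\pi^h$, unique factorization shows that the list of factors is invariant under $s_i\mapsto-s_i$. Apply (R1) and Theorem 3.2(c).

If $\varphi_\lambda$ is positive definite on $A$, then $\varphi_\lambda(g^{-1})=\overline{\varphi_\lambda(g)}$ on $KAK=G_n$. So the module generated by $\varphi_\lambda$ is equivalent to its Hermitian dual. The second hypothesis, Lemma 1.1 and the proof of Corollary 6.2 give this module a u.b. realization, and the first assertion applies. The converse is immediate. ∎

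*Remarks.* (1) Positive definiteness on $A$ is not enough by itself. On $GL(3,\mathbb C)$ take $\lambda=(t,0,-t)$ with $\frac12<t<1$. Then
$$\varphi_\lambda(e^H)=\prod_{i<j}\frac{\sinh t(H_i-H_j)}{t\,\sinh(H_i-H_j)}.$$
Each factor is positive definite on $A$. But by Corollary 6.2, $\varphi_\lambda$ is not a coefficient of any u.b. representation.

(2) The first assertion of Corollary 6.3 fails for $Sp(n,1)$, $n\ge2$. There Cowling's u.b. representations [C] include those with real parameter in the gap between the complementary series and the trivial representation.
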